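\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HHH}{\mathrm{H}}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\BG}[1]{\overline{BG(#1)}}

\title[McDuff's secondary class and homeomorphisms]{McDuff's secondary class and the Euler class of flat ball bundles with continuous holonomy}
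\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Calabi invariant extends to the group of area-preserving homeomorphisms of the disk. We prove that its higher-dimensional analog, McDuff's secondary class, has no such extension in any even dimension $n \geq 4$. We also prove that the real Euler class of flat $D^n$-bundles with volume-preserving continuous holonomy is non-zero exactly when $n$ is even and at least four. Thus the vanishing theorem behind the transgression formulas of Tsuboi and Maruyama holds for homeomorphisms in dimension two and fails in every higher even dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $D^n$ be the closed unit ball with its standard volume form $\omega$, and let $\Homeo_\omega(D^n)$ be the group of homeomorphisms of $D^n$ which preserve orientation and volume. We write $G^\delta$ for a topological group $G$ made discrete. The Euler class of the boundary sphere bundle defines a class
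\[
 e \in \HHH^n(B\Homeo_\omega(D^n)^\delta;\RR).
\]
By the work of Mitsumatsu and Hurder (\cite{Mit92}, \cite{HM94}), this class vanishes on the subgroup of diffeomorphisms. The vanishing produces a secondary class on the diffeomorphisms which fix the boundary. Tsuboi \cite{Tsu00} showed that for $n=2$ one obtains the Calabi invariant. Maruyama \cite{Mar24} showed that in general one obtains a class
\[
 c(D^n) \in \HHH^{n-1}(B\Diff_{\omega,0}(D^n,\partial D^n)^\delta;\RR)
\]
which refines McDuff's secondary class \cite{McD83a}. More generally, he defined $c(M)$ for every compact connected oriented $n$-manifold $M$ with a volume form and with $\HHH^l(M,\partial M;\RR)=0$ for $l<n$. It is non-zero exactly when $n$ is even.

Fathi \cite{Fat80} asked whether the Calabi invariant extends to a homomorphism on the group of compactly supported area-preserving homeomorphisms. Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith proved that it does \cite{CGHMSS2}, and Edtmair and Seyfaddini \cite{ES25} used this to extend helicity to topological flows without rest points. Since $c(D^2)$ is the Calabi invariant, Fathi's question makes sense in every even dimension. Our main result answers it negatively in all the remaining ones. The superscript $c$ stands for compact support.

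\begin{theorem}\label{thm:main}
Let $n\geq 4$ be even and let $M$ be as above. For every $r\in\RR$ there is a class
\[
 y\in \HHH_{n-1}(B\Diff^c_{\omega,0}(\Int M)^\delta;\QQ)
\]
with $\langle c(M),y\rangle=r$ whose image in $\HHH_{n-1}(B\Homeo^c_\omega(\Int M)^\delta;\QQ)$ is zero. In particular, $c(M)$ does not extend to the group of volume-preserving homeomorphisms.
\end{theorem}

No continuity or measurability is required of the extension. This matters, because the extensions in dimension two are themselves discontinuous.

We also determine when the vanishing theorem for the Euler class holds for homeomorphisms.

\begin{theorem}\label{thm:euler}
The class $e\in \HHH^n(B\Homeo_\omega(D^n)^\delta;\RR)$ is non-zero if and only if $n$ is even and $n\geq 4$.
\end{theorem}

Hence, for even $n\geq4$, there is a flat $D^n$-bundle over a closed oriented $n$-manifold with volume-preserving continuous holonomy and non-zero Euler number, and no class of the group of homeomorphisms fixing the boundary transgresses to the Euler class. For $n=2$, every action of a surface group on the closed disk by orientation- and area-preserving homeomorphisms has Euler number zero.

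The homeomorphisms needed for $n\geq 4$ are mild: they are bi-H\"older, and each is smooth outside a finite set. We do not compute the full homology of the homeomorphism groups, and we leave open whether the higher powers of $e$ are non-zero.

The proof of Theorem \ref{thm:main} is based on Mather's infinite repetition trick \cite{Mat71}. The trick does not apply directly. The copies of a cycle must have finite total volume, and dividing the volume by $N$ divides the value of $c(M)$ by $N^2$. The loss has to be made up without increasing the number of simplices, both in the cycles and in the homologies between them. (Le Roux \cite{LR10} related the simplicity problem in dimension two to a uniformity question of this kind.) In Section \ref{sec:null} we find a cycle which is the product of a flow along a thin solid torus and a cycle supported near a linking sphere. The loss can then be made up by running the flow faster. In Section \ref{sec:relative} we show that this cycle is the obstruction to filling a particular flat sphere bundle by a smooth volume-preserving flat ball bundle. The case $n=2$ of Theorem \ref{thm:euler} relies on the link spectral invariants of \cite{CGHMSS1}.

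\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Homology has rational coefficients unless otherwise stated, and $\HHH_*(K)$ means $\HHH_*(BK^\delta)$ when $K$ is a group. A \emph{ball} is a round open ball, and a \emph{similarity} is a map $x\mapsto \lambda x+b$ with $\lambda>0$.

For an open subset $U$ of a Euclidean space, set $G(U)=\Diff^c_{\omega,0}(U)$, and let $\BG{U}$ be the homotopy fiber of $BG(U)^\delta\to BG(U)$. We call a homeomorphism \emph{almost smooth} if it and its inverse are H\"older continuous and it is a $C^\infty$-diffeomorphism outside a finite set of interior points. Let $H(U)$ be the group of almost smooth, compactly supported, volume-preserving homeomorphisms of $U$.

\subsection{McDuff's secondary class}\label{subsec:c}
We recall the definition from \cite[Section 3]{Mar24}. Let $K$ be a subgroup of $\Diff_{\omega,0}(M,\partial M)$. Choose a primitive $\phi^{(n-1)}$ of $\omega$. For $l=n-2,\dots,0$, choose group cochains $\phi^{(l)}\colon K^{n-1-l}\to\Omega^l(M,\partial M)$ with $d\phi^{(l)}=\pm\delta\phi^{(l+1)}$. The restriction of $c(M)$ to $K$ is represented by $\int_M\phi^{(0)}\omega$, and it is independent of the choices.

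Suppose that the closure of a ball $U$ is embedded in $\Int M$, preserving volume, and let $K=G(U)$. Since $\HHH^l_c(U)=0$ for $l<n$, the cochains $\phi^{(l)}$ with $l\leq n-2$ can be chosen with compact support in $U$. So the restriction of $c(M)$ to $G(U)$ depends only on $U$, and we denote it by $c$. This class is compatible with inclusions of balls. Conjugation by a similarity which multiplies volume by $\kappa$ multiplies its values by $\kappa^2$.

\begin{theorem}[{\cite[Theorem 1.1]{Mar24}}]\label{thm:transgression}
There is an $(n-1)$-cochain $u$ on $\Diff_{\omega,0}(D^n)$ whose restriction to $\Diff_{\omega,0}(D^n,\partial D^n)$ is a cocycle representing $c(D^n)$, and such that $\delta u$ is the pullback of a cocycle on $\Diff_0(S^{n-1})$ representing a non-zero multiple of the Euler class.
\end{theorem}

\subsection{Volume-preserving Haefliger structures}\label{subsec:haefliger}
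Let $\Gamma$ be the groupoid of germs of $\omega$-preserving diffeomorphisms of $\RR^n$, and set $Y=B\Gamma$. We regard the map $Y\to B\SO(n)$ classifying the normal bundle as a fibration, with fiber $\Yb$. Haefliger $\Gamma$-structures with a prescribed normal bundle are classified by lifts to $Y$ \cite{Hae71}.

The standard structure on $\RR^n$ gives a map $\RR^n\to\Yb$. We collapse this contractible space to a base point in the mapping cylinder. The space of lifts over $U\subset\RR^n$ which are standard outside a compact set then becomes the space $\Map_c(U,\Yb)$ of compactly supported maps. The subscript $0$ denotes the component of the constant map.

\begin{theorem}[McDuff \cite{McD82}, \cite{McD83b}]\label{thm:mcduff}
Let $n\geq3$.
\begin{enumerate}[(1)]
\item The space $\Yb$ is $(n-1)$-connected, the transverse volume class gives an isomorphism $\pi_n(\Yb)\cong\RR$, and $\pi_{n+1}(\Yb)=0$.
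\item If $U$ is the interior of a compact connected smooth domain in $\RR^n$, then the classifying map $\BG{U}\to\Map_c(U,\Yb)_0$ induces an isomorphism on integral homology.
\end{enumerate}
\end{theorem}

We identify the homology of the two spaces in (2). The classifying map commutes with inclusions of open sets. It takes products of diffeomorphisms with disjoint supports to unions of maps with disjoint supports. Conjugation by a similarity $h$ corresponds to $F\mapsto h_\sharp\circ F\circ h^{-1}$, where $h_\sharp$ is the induced automorphism of $\Yb$. If $h$ multiplies volume by $\kappa$, then $h_\sharp$ multiplies $\pi_n(\Yb)$ by $\kappa$.

For $a\in\RR$, let $i_a\colon S^n\to\Yb$ represent $a\in\pi_n(\Yb)$. Let $n\geq4$ be even and let $U$ be a ball. Then $\Map_c(U,S^n)_0\simeq\Omega^n_0S^n$ has the rational homology of $S^{n-1}$, with the generator coming from $\pi_{2n-1}(S^n)\otimes\QQ$.

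\begin{definition}
Let $W_a(U)\subset \HHH_{n-1}(\BG{U})$ be the image of $\HHH_{n-1}(\Map_c(U,S^n)_0)\cong\QQ$ under composition with $i_a$.
\end{definition}

These subspaces have the following properties.
\begin{enumerate}[(W1)]
\item An inclusion of balls $U\subset U'$ maps $W_a(U)$ onto $W_a(U')$.
\item $W_{ka}(U)=W_a(U)$ for every non-zero integer $k$, because a self-map of $S^n$ of degree $k$ acts on $\pi_{2n-1}(S^n)\otimes\QQ$ by $k^2$.
\item A similarity $h$ which multiplies volume by $\kappa$ maps $W_a(U)$ onto $W_{\kappa a}(hU)$.
\end{enumerate}

\subsection{Link spectral invariants}
Give $S^2$ coordinates $(x,\vartheta)\in[0,1]\times\RR/\ZZ$ and the area form $\omega=dx\wedge d\vartheta$. The cap $D_A=\{x\leq A\}$ has area $A$.

\begin{theorem}[{\cite[Theorems 7.6 and 7.7]{CGHMSS1}; see also \cite[Sections 1 and 2]{CGHMSS2}}]\label{thm:link}
For each $k\geq1$ there is a $C^0$-continuous function $f_k\colon\Homeo_\omega(S^2)\to\RR$ with the following properties.
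\begin{enumerate}[(1)]
\item On the subgroup of homeomorphisms with compact support in $\{x<1/2\}$, it is a homogeneous quasimorphism of defect at most $2/k$.
\item Let $F_t$, $0\leq t\leq1$, be a smooth Hamiltonian supported in $\{x<1/2\}$, with time-one map $\varphi$. If $F_t$ takes a constant value $c_i(t)$ on the circle $\{x=i/(k+1)\}$ for each $1\leq i\leq k$, then
\[
 f_k(\varphi)=\frac1k\sum_{i=1}^k\int_0^1c_i(t)\,dt .
\]
\end{enumerate}
\end{theorem}

\section{A null-homology in the homeomorphism group}\label{sec:null}

In this section and the next, $n\geq4$ is even. The goal of this section is the following.

\begin{proposition}\label{prop:null}
For every ball $U$ and every $a\neq0$, the image of $W_a(U)$ in $\HHH_{n-1}(H(U))$ is zero.
\end{proposition}

It suffices to prove this for one pair $(U,a)$. Indeed, given another pair $(U',a')$, take a large integer $k$ and a similarity $h$ which multiplies volume by $|a'|/(k|a|)$ and satisfies $hU\subset U'$. By (W1)--(W3), conjugation by $h$ maps $W_a(U)$ onto $W_{a'}(U')$.

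From now on in this section, $U$ is the ball of radius $4$ about the origin. Fix an integer $\ell$ and set
\[
 N=\ell^{\,n-1},\qquad \lambda=N^{-1/n},\qquad h(x)=\lambda x .
\]
We take $\ell$ so large that $\lambda\leq 1/9$. Note that $1/\ell<\lambda$ and that $h$ divides volume by $N$.

\subsection{Infinite repetition}
Let $\Pi$ be the group of sequences $(g_j)_{j\geq0}$ in $G(U)$ such that the Lipschitz constants of $g_j^{\pm1}$ grow at most exponentially. Define homomorphisms $\pr_0\colon\Pi\to G(U)$ and $\theta\colon\Pi\to\Pi$ by
\[
 \pr_0((g_j)_j)=g_0,\qquad \theta((g_j)_j)=(hg_{j+1}h^{-1})_j .
\]
Fix a point $p$ with $|p|=12$, and let $U^+\supset U$ be the ball of radius $17$ about $p$.

\begin{lemma}\label{lem:swindle}
Let $z\in\HHH_{n-1}(\Pi)$ satisfy $\theta_*z=z$. Assume that $\pr_{0*}\otimes\id$ annihilates the reduced coproduct of $z$. Then $\pr_{0*}z$ vanishes in $\HHH_{n-1}(H(U^+))$.
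\end{lemma}

\begin{proof}
Let $\xi$ be the similarity of ratio $\lambda$ fixing $p$. The balls $\xi^jU$, $j\geq0$, have disjoint closures and converge to $p$. Set
\[
 \Phi((g_j)_j)=\prod_{j\geq0}\xi^jg_j\xi^{-j},\qquad
 \Phi'((g_j)_j)=\prod_{j\geq1}\xi^jg_j\xi^{-j}.
\]
These are volume-preserving homeomorphisms which are smooth outside $p$. They are also bi-H\"older. Indeed, there are constants $C_0,L>1$ such that the $j$-th factor $\gamma_j$ satisfies
\[
 |(\gamma_j(x)-x)-(\gamma_j(y)-y)|\leq C_0\min\{L^j|x-y|,\lambda^j\}\leq C_0|x-y|^{\kappa},
\]
where $0<\kappa<1$ is chosen with $L^\kappa\lambda^{1-\kappa}\leq1$. At most two factors move $x$ or $y$, and the same estimate applies to the inverses. So $\Phi$ and $\Phi'$ are homomorphisms $\Pi\to H(U^+)$.

We claim that $\Phi\theta$ and $\Phi'$ are conjugate in $H(U^+)$. The balls $hU$ and $\xi U$ have radius $4\lambda$. Their centers lie on the segment from $0$ to $p$, at distances $12$ and $12\lambda$ from $p$. Let $U_*$ be the ball of the same radius whose center lies on this segment at distance $12\sqrt\lambda$ from $p$. The closed convex hulls of $hU\cup U_*$ and $U_*\cup \xi U$ lie in the shells
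\[
 R_1=\{8\sqrt\lambda<|x-p|<16\},\qquad R_2=\{7\lambda<|x-p|<16\sqrt\lambda\},
\]
respectively. For a constant vector field $X$, cutting off a primitive of $\iota_X\omega$ gives a compactly supported divergence-free field. Hence there are $\tau_1\in G(R_1)$ translating $hU$ to $U_*$ and $\tau_2\in G(R_2)$ translating $U_*$ to $\xi U$. For each $i$ the shells $\xi^jR_i$ are disjoint, since $\lambda\leq1/9$. Thus $\Psi_i=\prod_{j\geq0}\xi^j\tau_i\xi^{-j}$ belongs to $H(U^+)$. On $U$ we have $\Psi_2\Psi_1\xi^jh=\xi^{j+1}$ for all $j\geq 0$, which proves the claim.

It follows that $\Phi'_*z=\Phi_*\theta_*z=\Phi_*z$. On the other hand, $\Phi$ is the pointwise product of the commuting homomorphisms $\pr_0$ and $\Phi'$. By the K\"unneth formula and the assumption on the coproduct, $\Phi_*z=\pr_{0*}z+\Phi'_*z$.
\end{proof}

\subsection{A circle and a linking sphere}
Let $C\subset\RR^2\times0$ be the unit circle with center $(-1,0,\dots,0)$. It passes through the origin. Let $S$ be the $(n-2)$-sphere of radius $1/2$ about the origin in the hyperplane $\{x_2=0\}$. Then $C$ and $S$ have linking number $\pm1$. The closure of $\bigcup_{s\geq1}sC$ is the half-plane $\{x_1\leq0\}\subset\RR^2\times0$ with the open disk bounded by $C$ removed, so it misses $S$. Choose a small $\varepsilon>0$ with
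\begin{equation}\label{eq:dist}
 \operatorname{dist}(sC,S)\geq3\varepsilon\qquad\text{for all }s\geq1 .
\end{equation}

Let $V\cong S^{n-2}\times\RR^2$ be the open $\varepsilon$-neighborhood of $S$. Write $S^1=\RR/\ZZ$. Polar coordinates about the center of $C$ give an embedding
\[
 \psi\colon S^1\times \overline{P}\to U,\qquad \psi(S^1\times0)=C,\qquad \psi^*\omega=dt\wedge dq_1\wedge\dots\wedge dq_{n-1},
\]
where $P$ is a ball about the origin in $\RR^{n-1}$. We take $P$ so small that $\psi(t,uq)$ lies within $u\varepsilon$ of $C$ for all $q\in\overline P$ and $0\leq u\leq1$. Set
\[
 T=\psi(S^1\times P),\qquad V'=U\setminus\psi(S^1\times\ell^{-1}\overline P).
\]
By \eqref{eq:dist}, we have $T\cap V=\emptyset$, and
\begin{equation}\label{eq:sV}
 sV\subset V'\qquad\text{for }\lambda\leq s\leq1 .
\end{equation}

\begin{lemma}\label{lem:stretch}
There is $g\in G(U)$ which is the identity on $hV$ and satisfies $gh\psi(t,q)=\psi(t,q/\ell)$.
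\end{lemma}

\begin{proof}
For $\lambda\leq s\leq1$, set
\[
 \psi_s(t,q)=s\cdot\psi\bigl(t,(\lambda/s)^{n/(n-1)}q\bigr).
\]
Then $\psi_\lambda=h\psi$, $\psi_1(t,q)=\psi(t,q/\ell)$, and $\psi_s^*\omega$ is independent of $s$. The image of $\psi_s$ lies within $\lambda\varepsilon$ of $sC$. By \eqref{eq:dist}, it misses the closure of $hV$. Let $X_s$ be the velocity field of this isotopy. The form $\iota_{X_s}\omega$ is closed on the image of $\psi_s$, hence exact, since $\HHH^{n-1}(S^1\times\overline P)=0$. Extend a smooth family of primitives to forms with compact support in $U\setminus h\overline V$. They define a volume-preserving isotopy, and we let $g$ be its final map.
\end{proof}

Consider the group $\mathcal A=C_c^\infty(P)\rtimes G(P)$. It acts on $T\cong S^1\times P$ by
\[
 (f,\varphi)\cdot(t,q)=(t+f(\varphi(q)),\varphi(q)),
\]
which gives a homomorphism $\mathcal A\to G(T)$. It has two commuting endomorphisms
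\[
 \mu(f,\varphi)=(N^2f,\varphi),\qquad
 \sigma(f,\varphi)=\bigl(f(\ell\,\cdot),\ \ell^{-1}\varphi(\ell\,\cdot)\bigr).
\]
By Lemma \ref{lem:stretch}, conjugation by $gh$ takes the action of $\gamma\in\mathcal A$ to the action of $\sigma(\gamma)$.

\begin{lemma}\label{lem:alpha}
There is $f\in C_c^\infty(P)$ with $\int f\neq0$ such that the class $\alpha\in\HHH_1(\mathcal A)$ of $(f,\id)$ satisfies $\mu_*\alpha=N^2\alpha$ and $\sigma_*\alpha=\alpha/N$.
\end{lemma}

\begin{proof}
The first equality holds for every $f$. For small $\eta>0$, choose $f\geq0$ supported in $[-\eta,\eta]^{n-1}$ whose translates under $\eta\ZZ^{n-1}$ sum to $1$. Set $f'=f(\ell\,\cdot)$ and $\mathcal L=(\eta/\ell)\ZZ^{n-1}$. The translates of $f'$ under $\mathcal L$ sum to $1$, and those of $f$ sum to $N$. Thus
\[
 f=\sum_{k\in\mathcal L}f'(\cdot-k)\,f,\qquad Nf'=\sum_{k\in\mathcal L}f'\,f(\cdot+k).
\]
Both sums are finite, and corresponding terms are translates of each other. For small $\eta$, each of these translations is realized on the relevant support by an element of $G(P)$. So corresponding terms are conjugate in $\mathcal A$, and $\alpha=N\sigma_*\alpha$.
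\end{proof}

The projections $T\to P$ and $V\to\RR^2$, followed by compactly supported maps of degree one, give compactly supported maps $T\to S^{n-1}$ and $V\to S^2$. Smashing them with $S^1$ and $S^{n-2}$, respectively, we obtain based maps
\[
 b_1\colon S^1\to\Map_c(T,S^n)_0,\qquad b_2\colon S^{n-2}\to\Map_c(V,S^n)_0 .
\]

The isotopy $(sf,\id)$, $0\leq s\leq 1$, defines a class $\overline\alpha\in\HHH_1(\BG{T};\ZZ)$ which has the same image in $\HHH_1(G(T))$ as $\alpha$. It is non-zero, since its flux is $\int f$. The one-point compactification of $T$ is homotopy equivalent to $S^{n-1}\vee S^n$, and $\pi_{n+1}(\Yb)=0$. So every element of $\pi_1\Map_c(T,\Yb)_0$ has the form $i_a\circ b_1$. By Theorem \ref{thm:mcduff},
\[
 \overline\alpha=[i_a\circ b_1]\qquad\text{for some }a\neq0 .
\]
With this $a$, set $\overline\beta=[i_a\circ b_2]\in\HHH_{n-2}(\BG{V})$, and let $\beta\in\HHH_{n-2}(G(V))$ be its image.

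\begin{lemma}\label{lem:beta}
We have $h_*\beta=\beta/N$ in $\HHH_{n-2}(G(V'))$.
\end{lemma}

\begin{proof}
The class $h_*\overline\beta$ is represented by the family $w\mapsto i_{a/N}\circ b_2(w)\circ h^{-1}$, $w\in S^{n-2}$. By \eqref{eq:sV}, this family is homotopic in $\Map_c(V',\Yb)$ to $i_{a/N}\circ b_2$. Since the adjoint of $b_2$ is a suspension, the homotopy class of $i_a\circ b_2$ is additive in $a$. Now apply Theorem \ref{thm:mcduff} to $V'$.
\end{proof}

\begin{lemma}\label{lem:hopf}
The image of $\overline\alpha\times\overline\beta$ in $\HHH_{n-1}(\BG{U})$ spans $W_a(U)$.
\end{lemma}

\begin{proof}
Let $Z=S^1\times S^{n-2}$, and let $F\colon Z\times U\to S^n$ be the union of $b_1$ and $b_2$. We must show that $F$ represents a non-zero class in $\HHH_{n-1}(\Map_c(U,S^n)_0)$. Let $\Omega$ be an $n$-form on $S^n$ of integral $1$. Write $F^*\Omega=d\zeta$ with $\zeta$ compactly supported. The Hopf invariant $\int_{Z\times U}\zeta\wedge d\zeta$ is an invariant of oriented bordism. Since $\Map_c(U,S^n)_0$ has the rational homology of $S^{n-1}$ and $n-1$ is odd, it depends only on the rational homology class.

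Take $\Omega$ to be a product of bump $1$-forms on $\RR^n\subset S^n$. Then
\[
 F^*\Omega=\nu_1\wedge d\gamma_1+\nu_2\wedge d\gamma_2 .
\]
Here $\nu_1$ and $\nu_2$ are top-degree forms of integral $1$ on $S^1$ and $S^{n-2}$, the forms $\gamma_i$ have compact support in $U$, and $d\gamma_1$ and $d\gamma_2$ are Thom forms of $C$ and $S$. With $\zeta=-\nu_1\wedge\gamma_1+\nu_2\wedge\gamma_2$, the two square terms in $\zeta\wedge d\zeta$ vanish. As $n$ is even, the two cross terms have equal integrals by the Stokes formula. The Hopf invariant is therefore
\[
 \pm2\int_U\gamma_1\wedge d\gamma_2=\pm2\operatorname{lk}(C,S)\neq0 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:null}]
Define homomorphisms $\rho\colon\mathcal A\times G(V)\to\Pi$ and $\rho'\colon\mathcal A\times G(V')\to\Pi$ by
\[
 \rho(\gamma,\varphi)=\bigl(\mu^j(\gamma)\,\varphi\bigr)_{j\geq0},\qquad
 \rho'(\gamma,\varphi)=\bigl(\sigma\mu^j(\gamma)\,\varphi\bigr)_{j\geq0}.
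\]
In each formula the two factors have disjoint supports, and the Lipschitz constants are $O(N^{2j})$. For $\varphi\in G(V)$, we have $\rho'(\gamma,\varphi)=\rho(\sigma(\gamma),\varphi)$. Regarding the element $g$ of Lemma \ref{lem:stretch} as a constant sequence, we also have
\[
 g\cdot\theta\rho(\gamma,\varphi)\cdot g^{-1}=\rho'(\mu(\gamma),h\varphi h^{-1}).
\]
Set $z=\rho_*(\alpha\times\beta)$. Lemmas \ref{lem:alpha} and \ref{lem:beta} give
\[
 \theta_*z=\rho'_*(\mu_*\alpha\times h_*\beta)=N\rho'_*(\alpha\times\beta)=N\rho_*(\sigma_*\alpha\times\beta)=z .
\]

The class $\alpha$ is primitive because it has degree one. The class $\beta$ is primitive because $\overline\beta$ corresponds to a spherical class. So the reduced coproduct of $z$ involves only $\rho_*(\alpha\times1)$ and $\rho_*(1\times\beta)$. Their images under $\pr_{0*}$ come from $\HHH_1$ and $\HHH_{n-2}$ of $\Map_c(U,S^n)_0$, and both groups are zero.

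By Lemma \ref{lem:swindle}, the class $\pr_{0*}z$ vanishes in $\HHH_{n-1}(H(U^+))$. By Lemma \ref{lem:hopf} and (W1), it spans the image of $W_a(U^+)$. This proves the proposition for the pair $(U^+,a)$, and hence for all pairs.
\end{proof}

\section{A relative cycle with non-zero Euler number}\label{sec:relative}

Set $n=2m$, $v=\vol(D^n)$ and $G=G(\Int D^n)$. Since $G$ acts trivially on the boundary sphere, the Euler class defines a relative class on the pair $(\Diff_{\omega,0}(D^n),G)$, which we also denote by $e$.

\begin{proposition}\label{prop:relative}
There is a class $x\in\HHH_n(\Diff_{\omega,0}(D^n),G)$ such that $\langle e,x\rangle\neq0$ and $\partial x\in\HHH_{n-1}(G)$ lies in the image of $W_v(\Int D^n)$.
\end{proposition}

We start from the flat bundles of Milnor \cite{Mil58}, which we need over $\QQ$.

\begin{lemma}\label{lem:milnor}
There are a closed oriented aspherical surface $\Sigma$ and a homomorphism $\pi_1\Sigma\to\SL_2(\QQ)$ with non-zero Euler number.
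\end{lemma}

\begin{proof}
Otherwise the real Euler class of $\SL_2(\QQ)$ vanishes. Then the preimage of $\SL_2(\QQ)$ in the universal cover of $\SL_2(\RR)$ has a homomorphism $\chi$ to $\RR$ which is injective on $\pi_1\SL_2(\RR)=\ZZ$. Lift each elementary matrix along its one-parameter subgroup. Such a lift is conjugate to its fourth power, so $\chi$ vanishes on it. The quarter turn is a product of three elementary matrices, so it has a lift in the kernel of $\chi$. But the fourth power of any lift of the quarter turn is an odd element of $\ZZ$, a contradiction.
\end{proof}

Let $B=\Sigma^m$ and $\pi=\pi_1B$. The block diagonal action of $\pi$ on $\QQ^n$ defines a flat vector bundle $E\to B$ with $\langle e(E),[B]\rangle\neq0$. The germ of its foliation along the zero section defines a lift $s_E\colon B\to Y$.

Let $Y_\QQ\to B\SO(n)$ be the fiberwise rationalization of $Y$, and let $S^n_\QQ$ be the rationalized sphere. The next lemma lets us avoid the unknown homotopy groups of $\Yb$.

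\begin{lemma}\label{lem:affine}
The lift $s_E$, placed on $B\times\{*\}$, extends to a lift $\widehat s\colon B\times S^n_\QQ\to Y_\QQ$ of the pullback of $E$ whose restriction to $\{b\}\times S^n$ represents $i_v$.
\end{lemma}

\begin{proof}
Let $a_1=-2$, let $a_2,\dots,a_{m-1}$ be distinct odd primes, and let $a_m=|a_1\cdots a_{m-1}|^{-1}$. The block diagonal matrix
\[
 J=\operatorname{diag}(a_1I_2,\dots,a_mI_2)\in\SL_n(\QQ)
\]
commutes with $\pi$, so it extends the action on $\QQ^n$ to $\Lambda=\pi\times\ZZ$. The eigenvalues of $J$ on $\bigwedge^*\QQ^n$ are the numbers $\prod a_i^{k_i}$ with $k_i\in\{0,1,2\}$. Such a number has absolute value $1$ only if all the $k_i$ are equal, and it is $-1$ if they all equal $1$. Thus $J-1$ is invertible on $\bigwedge^j\QQ^n$ for $0<j<n$. A central element acts trivially on group homology and cohomology, so those of $\Lambda$ vanish with coefficients in these modules and their duals.

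Let $X=B(\QQ^n\rtimes\Lambda)^\delta$. It fibers over $B\Lambda$ and has a section. By the previous paragraph, only the rows $0$ and $n$ of the rational Serre spectral sequence are non-zero. Hence
\[
 \HHH^*(X,B\Lambda;\QQ)\cong\HHH^{*-n}(B\Lambda;\QQ).
\]
Let $u\in\HHH^n(X,B\Lambda;\QQ)$ restrict to a generator of the top integral cohomology of the torus $B\ZZ^n$. Multiplication by $2$ on $\QQ^n$ induces an automorphism of $X$ which acts on all of $\HHH^*(X,B\Lambda;\QQ)$ by $2^n$. It multiplies $u^2$ by $4^n$, so $u^2=0$.

The space $S^n_\QQ$ is the homotopy fiber of the cup square $K(\QQ,n)\to K(\QQ,2n)$. Therefore $u$ lifts to a map $(X,B\Lambda)\to(S^n_\QQ,*)$. Together with the projection it gives a map
\[
 q\colon X\to B\Lambda\times S^n_\QQ ,
\]
which is a rational homology equivalence by comparison of the spectral sequences.

Let $(y,\gamma)\in\QQ^n\rtimes\Lambda$ act on $\RR^n$ by $w\mapsto\gamma w+v^{1/n}y$. This action preserves volume. It gives a lift $X\to Y$ of the linear flat bundle pulled back from $B\Lambda$. This lift restricts to $s_E$ on $B$. Its volume class restricts to $vu$ on the fiber, after a choice of the sign of $u$.

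The obstructions to extending the resulting lift to $Y_\QQ$ over the mapping cylinder of $q$ lie in the relative cohomology of $q$ with coefficients in $\pi_*(\Yb)\otimes\QQ$. These coefficients are untwisted, since $B\SO(n)$ is simply connected. So the obstructions vanish, and we obtain a lift on $B\Lambda\times S^n_\QQ$. Restrict it to $B\times S^n_\QQ$, and adjust it by a vertical homotopy so that it equals $s_E$ on $B\times\{*\}$. Its volume class takes the value $v$ on $S^n$.
\end{proof}

Choose a metric on $E$ compatible with its volume form, and let $D(E)$ and $S(E)$ be the unit ball and sphere bundles. We next construct a flat structure near the boundary of $D(E)$, using the classical action on densities (the Maharam extension).

Identify the total space of $\bigwedge^{n-1}T^*S^{n-1}$ with $S^{n-1}\times\RR$ by means of the round volume form. The differential of the tautological form is a volume form on it, invariant under all diffeomorphisms of $S^{n-1}$. The group $\SL_n(\RR)$ acts on the sphere of rays, and hence on $S^{n-1}\times\RR$. The map
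\begin{equation}\label{eq:cone}
 \RR^n\setminus\{0\}\to S^{n-1}\times(0,\infty),\qquad w\mapsto\bigl(w/|w|,\ |w|^n/n\bigr),
\end{equation}
is volume-preserving and $\SL_n(\RR)$-equivariant. Indeed, it pulls the tautological form back to the invariant form $\frac1n\iota_w\omega$. In particular, $S(E)\times\RR$ is a volume-preserving flat bundle in which $S(E)\times0$ is invariant.

Choose a smooth function $\varrho\colon(0,1]\to\RR$ with $\varrho(r)=r^n/n$ for $r\leq2/3$ and $\varrho(r)=(r^n-1)/n$ near $r=1$. Pull back the foliation of $S(E)\times\RR$ by the map
\[
 w\mapsto(w/|w|,\varrho(|w|)).
\]
By \eqref{eq:cone}, the result agrees with the linear foliation of $E$ for $0<|w|<2/3$. So it extends to a $\Gamma$-structure $\mathcal H$ on $D(E)$. The derivative of \eqref{eq:cone} identifies its normal bundle with the vertical tangent bundle, and this identification is the natural one near the zero section and near the boundary. Near the boundary, $\mathcal H$ is a flat structure which preserves $\omega$ and the boundary. The total volume of a fiber with respect to $\mathcal H$ is zero, because $\varrho$ tends to $0$ at both ends of $(0,1]$.

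\begin{proof}[Proof of Proposition \ref{prop:relative}]
We compare three fibrations over $B$.

Let $\mathcal F$ be the realization of the following simplicial set. A $k$-simplex consists of a smooth map $\Delta^k\to B$ and a volume-preserving flat structure on the pullback of $D(E)$ which agrees with $\mathcal H$ near the boundary. A flat structure over a simplex is a trivialization up to a constant change. Thus, by isotopy extension and Moser's theorem, $\mathcal F\to B$ is a fibration with fiber $\overline{BG}$. The tautological flat bundle is classified by a map
\begin{equation}\label{eq:classify}
 (\mathcal F,\overline{BG})\to(B\Diff_{\omega,0}(D^n)^\delta,BG^\delta).
\end{equation}
Its boundary sphere bundle is pulled back from $B$.

Let $\mathcal S\to B$ have as its fiber over $b$ the space of lifts to $Y_\QQ$ of the tangent bundle of $D(E_b)$ which agree with the lift of $\mathcal H$ near the boundary and have total volume $v$. By Theorem \ref{thm:mcduff} (1), this fiber is the component of the standard lift. It is homotopy equivalent to $\Omega^n_0\Yb_\QQ$. Classifying the $\Gamma$-structure of a flat bundle gives a map $\mathcal F\to\mathcal S$ over $B$. On fibers, this is McDuff's map followed by rationalization, so it is a rational homology equivalence. By the Serre spectral sequence,
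\begin{equation}\label{eq:compare}
 \HHH_*(\mathcal F,\overline{BG})\cong\HHH_*(\mathcal S,\mathcal S_b).
\end{equation}

Finally, let $\mathcal M\to B$ have as its fiber the space of maps $(D(E_b),S(E_b))\to(S^n_\QQ,*)$ of degree one. After a homotopy, the lift of $\mathcal H$ is the pullback of $s_E$ on the bundle of balls of radius $1/2$. Given $F\in\mathcal M_b$, replace the lift on this smaller ball by $w\mapsto\widehat s(b,F(2w))$, with $\widehat s$ as in Lemma \ref{lem:affine}. This changes the total volume from $0$ to $v$, and so defines a map $\mathcal M\to\mathcal S$ over $B$. Up to translation of components, it is $\Omega^ni_v$ on each fiber. Hence it maps $\HHH_{n-1}(\mathcal M_b)$ onto $W_v(\Int D^n)$.

The fiber $\mathcal M_b$ is a $K(\QQ,n-1)$. So $\mathcal M$ has a section over the complement of an open $n$-disk in $B$. This section gives a class in $\HHH_n(\mathcal M,\mathcal M_b)$ which projects to $[B]$. Map it to $\HHH_n(\mathcal S,\mathcal S_b)$, and apply \eqref{eq:compare} and \eqref{eq:classify}. The resulting class $x$ has $\partial x$ in the image of $W_v(\Int D^n)$, and
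\[
 \langle e,x\rangle=\langle e(E),[B]\rangle\neq0 . \qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Let $x$ be as in Proposition \ref{prop:relative} and $u$ as in Theorem \ref{thm:transgression}. Then
\[
 \langle c,\partial x\rangle=\langle\delta u,x\rangle
\]
is a non-zero multiple of $\langle e,x\rangle$. So $c$ is non-zero on $W_v(\Int D^n)$. By (W1)--(W3) and the scaling rule of Section \ref{subsec:c}, there is a constant $c_0\neq0$ such that
\[
 \langle c,W_a(U)\rangle=\QQ\,c_0a^2
\]
for every ball $U$ and every $a\neq0$.

Embed the closure of a small ball $U$ in $\Int M$, preserving volume. Given $r\in\RR$, choose $a\neq0$ with $r\in\QQ\,c_0a^2$, and choose a class in $W_a(U)$ on which $c$ takes the value $r$. Let $y$ be its image in $\HHH_{n-1}(\Diff^c_{\omega,0}(\Int M))$. Then $\langle c(M),y\rangle=r$. By Proposition \ref{prop:null}, the chosen class already vanishes in $\HHH_{n-1}(H(U))$. Hence $y$ vanishes in $\HHH_{n-1}(\Homeo^c_\omega(\Int M))$. \qed

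\section{Proof of Theorem \ref{thm:euler}}

For odd $n$, the real Euler class of every oriented $S^{n-1}$-bundle is zero. It remains to consider even $n$.

\subsection{The case $n\geq4$}
Let $\widehat H\subset\Homeo_\omega(D^n)$ be the subgroup of almost smooth homeomorphisms. Let $x'\in\HHH_n(\widehat H,H(\Int D^n))$ be the image of the class $x$ of Proposition \ref{prop:relative}. By Proposition \ref{prop:null}, we have $\partial x'=0$. So $x'$ is the image of a class $\widehat x\in\HHH_n(\widehat H)$. Since $H(\Int D^n)$ acts trivially on the boundary,
\[
 \langle e,\widehat x\rangle=\langle e,x\rangle\neq0 .
\]
Thus $e$ is non-zero on $\widehat H$, and hence on $\Homeo_\omega(D^n)$.

\subsection{The case $n=2$}
We show that every homomorphism from the fundamental group of a closed oriented surface of genus $g\geq1$ to $\Homeo_\omega(D^2)$ has Euler number zero. After rescaling, identify $D^2$ with the cap $D_A\subset S^2$, where $A<1/2$ is irrational. Fix $k\geq1$. Choose $\varepsilon>0$ such that $[A-2\varepsilon,A+2\varepsilon]$ lies in $(0,1/2)$ and contains none of the numbers $i/(k+1)$.

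Let $K$ be the group of area-preserving homeomorphisms of $S^2$ which preserve $D_A$ and are the identity outside $D_{A+\varepsilon}$. The restriction $K\to\Homeo_\omega(D_A)$ is surjective. To see this, extend the boundary homeomorphism over the annulus $R=\{A\leq x\leq A+\varepsilon\}$ using an isotopy to the identity. Then correct the area on $R$, relative to its boundary, by the Oxtoby--Ulam theorem (\cite{OU41}; see also \cite{Fat80}).

For $\varphi\in K$, let $\Delta_\varphi\colon R\to\RR$ be the continuous angular displacement of $\varphi$ which vanishes on the outer boundary. Since $\Delta_{\varphi\psi}=\Delta_\varphi\circ\psi+\Delta_\psi$, the map $\varphi\mapsto\int_R\Delta_\varphi\,\omega$ is a homomorphism.

Lift the images of the standard generators of the surface group to $K$, and let $\varphi$ be the product of the $g$ commutators in the surface relation. Then $\varphi$ is the identity on $D_A$, and $\int_R\Delta_\varphi\,\omega=0$. On the inner boundary of $R$, the function $\Delta_\varphi$ is an integer $\nu$, which is the Euler number up to sign. By Theorem \ref{thm:link} (1),
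\begin{equation}\label{eq:defect}
 |f_k(\varphi)|\leq4g/k .
\end{equation}

\begin{lemma}\label{lem:fk}
We have
\[
 f_k(\varphi)=\frac{\nu}{k}\sum_{1\leq i<A(k+1)}\Bigl(A-\frac{i}{k+1}\Bigr).
\]
\end{lemma}

\begin{proof}
The homeomorphism $\varphi$ has compact support in the open annulus $R'=\{A-\varepsilon<x<A+2\varepsilon\}$. By the smoothing theorem for area-preserving homeomorphisms of surfaces (\cite{Oh06}, \cite{Sik07}), it is a uniform limit of area-preserving diffeomorphisms $\varphi_j$ with compact support in $R'$.

The angular displacements $\Delta_j$ of $\varphi_j$ on $R'$ converge uniformly to that of $\varphi$. The latter equals $\nu$ for $x\leq A$ and $0$ for $x\geq A+\varepsilon$. So for large $j$ we have $\Delta_j=\nu$ near the inner boundary of $R'$, and
\[
 \int_{R'}\Delta_j\,\omega\to\nu\varepsilon .
\]

By the description of the mapping class group of the annulus and Moser's theorem, $\varphi_j$ is isotopic to a standard $\nu$-fold twist through compactly supported area-preserving diffeomorphisms of $R'$. Hence $\varphi_j$ is the time-one map of an area-preserving isotopy which is the rotation by $\nu t$ on $D_{A-\varepsilon}$ and the identity outside $D_{A+2\varepsilon}$.

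Let $F_t$ be its Hamiltonian, normalized to vanish outside $D_{A+2\varepsilon}$, with the convention $\dot\vartheta=-\partial F_t/\partial x$. (The opposite convention changes only the overall sign.) On $D_{A-\varepsilon}$ we have $F_t=\nu(A-\varepsilon-x)+\kappa(t)$, where
\[
 \int_0^1\kappa(t)\,dt=\int_0^1\!\!\int_{R'}-\frac{\partial F_t}{\partial x}\,\omega\,dt=\int_{R'}\Delta_j\,\omega .
\]
Thus $\int_0^1F_t\,dt$ tends to $\nu(A-x)$ on $D_{A-\varepsilon}$ as $j\to\infty$. None of the circles $\{x=i/(k+1)\}$ meets $R'$. The formula now follows from Theorem \ref{thm:link} (2) and the continuity of $f_k$.
\end{proof}

As $k\to\infty$, the right-hand side in Lemma \ref{lem:fk} tends to $\nu A^2/2$. The integer $\nu$ does not depend on $k$, so \eqref{eq:defect} gives $\nu=0$. This completes the proof of Theorem \ref{thm:euler}. \qed

\end{document}
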